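# The relative Mordell–Lang conjecture above the CM points of an abelian scheme

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal A\to S$ be an abelian scheme of maximal variation. Consider a closed subvariety $X$ of $\mathcal A$ and a finitely generated group $\Gamma$ of sections, all defined over the algebraic numbers.

We prove that, at the CM points of a dense open subset of $S$, every division point of the specialization of $\Gamma$ which lies on $X$ comes from the generic fibre of $X$. This settles the relative Mordell–Lang conjecture above CM points, with no restriction on the dimensions of $S$ and $X$ or on the rank of $\Gamma$. It also gives an André–Oort theorem for the loci $\gamma^{-1}(X)$ which is uniform in $\gamma\in\Gamma$.

We do not bound the coefficients of the linear relations which occur. They become constants of a derivation, constructed from the $p$-adic Galois action on CM points.

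## 1. Introduction

Let $S$ be an irreducible quasi-projective variety over $\overline{\mathbb Q}$, with geometric generic point $\bar\eta$. Let $\pi:\mathcal A\to S$ be an abelian scheme of relative dimension $g$, and let $\Gamma\subset\mathcal A(S)$ be a finitely generated group. We use the following terms.

- $\mathcal A$ has *maximal variation* if its moduli map is generically finite.
- $s\in S(\overline{\mathbb Q})$ is a *CM point* if $\mathcal A_s$ has complex multiplication.
- A *$\Gamma$-multisection* is an irreducible component of $[N]^{-1}\gamma(S)$, with $N\ge1$ and $\gamma\in\Gamma$.

For a geometric point $s$ of $S$, put
$$\Gamma_s^{\rm div}=\{x\in\mathcal A_s:\ Nx=\gamma(s)\text{ for some }N\ge1,\ \gamma\in\Gamma\}.$$
For a closed subvariety $X\subset\mathcal A$, put
$$X(\Gamma)=\bigcup_{s\in S(\overline{\mathbb Q})}X_s\cap\Gamma_s^{\rm div},\qquad X(\Gamma)_{\rm CM}=\bigcup_{s\ {\rm CM}}X_s\cap\Gamma_s^{\rm div}.$$
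The Mordell–Lang Theorem describes each term of these unions. Barroero, Capuano, Ge and Tropeano [BCGT] propose the following statement about the whole union, and show that it follows from Pink's conjecture.

**Conjecture 1.1** (Relative Mordell–Lang). *Suppose that $X$ is irreducible, dominates $S$ and has geometrically irreducible generic fibre. Suppose that $X_{\bar\eta}$ lies in no translate of a proper abelian subvariety by a point of $\Gamma^{\rm div}_{\bar\eta}$. If $\dim X<g$, then $X(\Gamma)$ is not Zariski dense in $X$.*

The case $\Gamma=0$ is the relative Manin–Mumford Theorem of Gao and Habegger [GH]. In [BCGT] the conjecture is proved for images of sections in powers of an abelian scheme whose simple factors have maximal variation. For a fixed abelian variety, the full Zilber–Pink conjecture has recently been established [OAI].

Above CM points, the case $\Gamma=0$ is the mixed André–Oort Theorem, due to Habegger [Ha] for elliptic families and to Gao and Tsimerman [Ga1], [Ts] in general. Barroero [Ba] and Ferrigno [Fe] treat curves $X$, and they allow all proper subgroups of the CM fibres. Buium and Poonen [BP] and Pila and Tsimerman [PT] study linear relations among images of CM points in a fixed elliptic curve. The mixed hybrid conjecture of Richard and Yafaev (see [RY], [Hy]) also combines André–Oort with Mordell–Lang. Its points come from one fixed abelian variety, whereas ours are values of sections.

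The approach of [GH], [BCGT], [Ba] and [Fe] starts from a height estimate, and uses it to bound the coefficients of a relation in terms of the degree of the point. When the fibres of $X$ have positive dimension and $\Gamma$ has large rank, the variety which encodes the problem is degenerate, and the bounded height theorem used in [BCGT] no longer applies.

We use a method in which the size of the coefficients plays no role. Our main result is the following.

**Theorem 1.2.** *Suppose that $\mathcal A$ has maximal variation, and let $X\subset\mathcal A$ be a closed subvariety. There is a dense open $S^\circ\subset S$ such that every $\Gamma$-multisection which meets $X$ above a CM point of $S^\circ$ is contained in $X$.*

We deduce Conjecture 1.1 above CM points, without the hypothesis on $\dim X$.

**Theorem 1.3.** *Suppose that $\mathcal A$ has maximal variation, and that $X$ is irreducible and dominates $S$. If $X(\Gamma)_{\rm CM}$ is Zariski dense in $X$, then every irreducible component of $X_{\bar\eta}$ is a translate of an abelian subvariety by a point of $\Gamma_{\bar\eta}^{\rm div}$.*

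Conjecture 1.1 for arbitrary parameters $s$ is not proved here.

**Corollary 1.4.**

1. *If $\mathcal A$ has maximal variation, then $\Gamma\to\mathcal A_s$ is injective for all CM points $s$ of a dense open subset of $S$.*
2. *Suppose that the moduli map is quasi-finite, and let $X\subset\mathcal A$ be closed. There are irreducible closed subvarieties $S_1,\dots,S_k$ of $S$ such that, for every $\gamma\in\Gamma$, the Zariski closure of the CM points of $\gamma^{-1}(X)$ is a union of some of the $S_j$.*

For instance, let $P,Q$ be points of abscissas $2,3$ on the Legendre curve with parameter $\lambda$. Consider all the equations
$${\rm x}(aP+bQ)+{\rm x}(cP+dQ)=1,\qquad a,b,c,d\in\mathbb Z,$$
which do not hold identically in $\lambda$. Taken together, they have only finitely many CM solutions.

To prove Theorem 1.2, we view a sequence of counterexamples as one point over an ultrapower of $\mathbb C_p$. The relations which they satisfy become one linear form $\phi$. The argument then has two parts.

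1. We construct a derivation which kills $\phi$, moves the modulus, and puts the Gauss–Manin connection in constant form (Proposition A, §8). If the local degrees at $p$ are unbounded, it comes from the Galois symmetries of the CM points. If they are bounded, it comes from $p$-adic point counting.
2. We integrate the derivation over $\mathbb C$ and apply the Ax–Schanuel Theorem. The relations then persist above weakly special subvarieties of positive dimension (Proposition B, §9). This allows an induction on $\dim S$.

Several ideas come from earlier work. Treating the coefficients as parameters in a relation among $p$-adic logarithms goes back to Skolem and Chabauty. Lifts of Frobenius are applied to CM points in [Sc] and [BP]. The descent of a tangent space to a fixed field follows an idea of Pillay and Ziegler [PiZ], and §3 adapts the use of derivations in [Wi]. The counting step is a $p$-adic form of the Pila–Zannier strategy [PZ].

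## 2. Preliminaries

### 2.1. Cosets

For a closed subvariety $Z$ of an abelian variety, let ${\rm Ue}(Z)$ be the union of the cosets of positive dimension contained in $Z$. If $Z$ is irreducible with finite stabilizer, then ${\rm Ue}(Z)\ne Z$ by [Ka].

**Theorem 2.1** ([Fa], [Hi]; uniform form [GGK]). *Let $Z$ be an irreducible subvariety of a polarized abelian variety in characteristic $0$. The points of $Z$ in a subgroup of finite rank are covered by finitely many cosets contained in $Z$. Their number is bounded in terms of the rank, the degree of $Z$ and the ambient dimension.*

**Lemma 2.2.** *For $X\subset\mathcal A$ closed, ${\rm Ue}(X)=\bigcup_s{\rm Ue}(X_s)$ is Zariski closed.*

*Proof.* For $v\in{\rm Lie}\,\mathcal A_s$, let $D_v$ be the associated invariant vector field. The conditions $(D_v^kf)(x)=0$, for all $k$ and all local equations $f$ of $X$, define a closed subset of $X\times_S\mathbb P({\rm Lie}\,\mathcal A)$. They say that $x+\exp(\mathbb Cv)\subset X_s$, and the Zariski closure of $x+\exp(\mathbb Cv)$ is a coset. So ${\rm Ue}(X)$ is the image of this closed set under a proper map. ∎

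### 2.2. Frames and periods

Let $\mathbb M$ be the moduli scheme over $\mathbb Z[1/3]$ of principally polarized abelian varieties of dimension $g$ with level $3$ structure. Write $A_m$ for the abelian variety at $m\in\mathbb M$. Let $\mathbb Y$ be the $(r+1)$-th fibre power of the universal abelian scheme.

A point $y\in A_m^{r+1}$ defines the 1-motive $[\mathbb Z\to A_m^{r+1}]$, $1\mapsto y$. The covariant de Rham realizations form an exact sequence of vector bundles on $\mathbb Y$,
$$0\to\mathcal H^{r+1}\to\mathcal M\to\mathcal O\to0 .$$
It carries the Gauss–Manin connection $\nabla$, which is defined over $\mathbb Q$. The Hodge subbundle ${\rm Fil}\,\mathcal M$ is an extension of $\mathcal O$ by $({\rm Fil}\,\mathcal H)^{r+1}$, and $\mathcal H_y/{\rm Fil}\,\mathcal H_y={\rm Lie}\,A_m$.

A *frame* at a point $y$ over a field $k$ consists of a basis $e_1,\dots,e_{2g}$ of $\mathcal H_y$ and a lift $e_0\in\mathcal M_y$ of $1$. It gives a basis of $\mathcal M_y$. The *period* of $y$ in this frame is the pair $(\tau,z)$, where $\tau\subset k^{2g}$ corresponds to ${\rm Fil}\,\mathcal H_y$, and $z\in(k^{2g}/\tau)^{r+1}$ is defined by $e_0-z\in{\rm Fil}\,\mathcal M_y$.

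For $\phi=(\phi_0,\dots,\phi_r)\in k^{r+1}$ we write $\phi(z)=\sum\phi_jz_j$. For integral $\phi$ we define $\phi(y)\in A_m$ in the same way.

By the Kodaira–Spencer isomorphism, $\nabla_v$ preserves ${\rm Fil}\,\mathcal H$ if and only if the tangent vector $v$ maps to zero on $\mathbb M$. In particular, in a horizontal frame the map $m\mapsto\tau$ is an immersion.

### 2.3. Weakly special subvarieties

Consider a section of an abelian scheme over an irreducible variety in characteristic $0$. We call it *isotrivial* if, after a finite surjective base change, a non-zero multiple of it is the image of a constant section under a homomorphism from a constant abelian scheme.

Isotrivial sections form a group. An isotrivial section with a zero vanishes identically. Indeed, the kernel of such a homomorphism is constant, so the section is torsion, and a torsion section with a zero is zero.

**Theorem 2.3.** *Let $W\subset\mathbb Y_{\mathbb C}$ be weakly special, with image $S_W\subset\mathbb M_{\mathbb C}$.*

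1. ([Ga2, §5]) *After a finite base change, $W$ is a translate of an abelian subscheme by an isotrivial section.*
2. ([Mo, §4]) *There are connected Shimura varieties ${\rm Sh}_1,{\rm Sh}_2$, a finite morphism $\nu:{\rm Sh}_1\times{\rm Sh}_2\to\mathbb M$ over $\overline{\mathbb Q}$, and $b\in{\rm Sh}_2(\mathbb C)$ such that $S_W=\nu({\rm Sh}_1\times\{b\})$. A pair is sent by $\nu$ to a CM point exactly when both of its entries are special.*

**Theorem 2.4** (Ax–Schanuel). *Let $y(t)$ be a non-constant holomorphic germ in $\mathbb Y(\mathbb C)$, with period $(\tilde\tau,\tilde z)$ in a horizontal frame. Let $W$ be the smallest weakly special subvariety containing the germ. If $\alpha_1,\dots,\alpha_k\in\mathbb C$ are linearly independent over $\mathbb Q$, then*
$${\rm trdeg}_{\mathbb C}\,\mathbb C(t,e^{\alpha_1t},\dots,e^{\alpha_kt},y,\tilde\tau,\tilde z)\ge\dim W+k+1 .$$

This follows from the theorem of Gao–Klingler [GK, Theorem 1.1] and Chiu [Ch], applied to $\mathcal M$ together with the Kummer variations on $\mathbb Y\times\mathbb G_m^k$. Their lower bound is $1$ plus the dimension of an orbit of the connected monodromy group of the Zariski closure of the germ. The $e^{\alpha_jt}$ are multiplicatively independent modulo constants, so this group surjects onto $\mathbb G_a^k$. That quotient has weight $-2$, while the monodromy Lie algebra of $\mathcal M$ has weights $0$ and $-1$. Hence the group is a direct product, and the orbit has dimension $\dim W+k$.

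### 2.4. $p$-adic periods

Fix a prime $p\ge5$ and an embedding $\overline{\mathbb Q}\subset\mathbb C_p$. For $y\in\mathbb Y(\mathcal O_{\mathbb C_p})$ with reduction $\bar y$, let $D(\bar y)$ be the covariant Dieudonné isocrystal of the reduced 1-motive.

We cover $\mathbb Y_{\mathbb Z_{(p)}}$ by finitely many affine open sets $V$, called *charts*. We require that $\mathcal M$ is free on each chart, and that each chart lies above an affine open subset of $\mathbb M$. We fix affine coordinates on $V$ over $\mathbb Z_{(p)}$. Powers $y^q$ are taken coordinatewise, and $|\cdot|$ is the maximum norm.

**Theorem 2.5.**

1. *There is an isomorphism $\mathcal M_y\cong D(\bar y)\otimes\mathbb C_p$, functorial in the 1-motive and compatible with Galois conjugation.*
2. *Let $q\ge1$ be a power of $p$, and let $\rho<1$ lie in $p^{\mathbb Q}$. On the affinoid*
$$\mathfrak T(q,\rho)=\{(y,y')\in V(\mathcal O_{\mathbb C_p})^2:\ |y'-y^q|\le\rho\},$$
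*the relative $q$-Frobenius $D(\bar y)\to D(\bar y')$ induces an isomorphism $\epsilon:\mathcal M_y\to\mathcal M_{y'}$. It is rigid analytic, defined over $\mathbb Q_p$, and horizontal.*

For $q=1$ the relative Frobenius is the identity. The theorem expresses that the Dieudonné crystal of a $p$-divisible group gives a convergent $F$-isocrystal; see [dJ, §5] and [RZ, Proposition 5.15]. For a 1-motive this crystal realizes $(\mathcal M,\nabla)$, by [ABV] and [AB].

The point $\bar y$ is torsion, so the reduced 1-motive splits canonically up to isogeny. This gives a lift $e_0\in\mathcal M_y$ of $1$, compatible with $\epsilon$ and with Galois conjugation. We call a frame *canonical* if it contains this $e_0$.

**Lemma 2.6.** *If $\phi\in\mathbb Z^{r+1}$ and $\phi(y)=0$, then $\phi(z)=0$ in every canonical frame.*

*Proof.* The form $\phi$ defines a morphism $[\mathbb Z\to A_m^{r+1}]\to[0\to A_m]$. Its realization respects ${\rm Fil}$. On the special fibre it vanishes on the summand $[\mathbb Z\to0]$, so it kills $e_0$. ∎

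### 2.5. CM points

**Theorem 2.7.** *Let $m\in\mathbb M(\overline{\mathbb Q})$ be a CM point of degree $D$ over $\mathbb Q$.*

1. *The reflex field $E^*$ has degree at most $2^g$, and $E^*(m)/E^*$ is abelian. The conjugates of $A_m$ over $E^*$ are isogenous. Moreover $A_m$ has potentially good reduction everywhere.*
2. *There are only finitely many CM points of bounded degree.*
3. *Any two isogenous conjugates of $A_m$ are joined by an isogeny $\psi$ with ${\rm Tr}(\psi^\dagger\psi)\le cD^\kappa$. Here $\dagger$ is the adjoint for the polarizations, and $c,\kappa$ depend only on $g$.*

Part 1 is the classical theory of complex multiplication, and part 2 follows from [Ts].

For part 3, let $\delta$ be the absolute discriminant of the centre of ${\rm End}\,A_m$. By [Ts], $\delta$ is polynomially bounded in $D$. The variety $A_m$ is isogenous to a product of simple varieties with CM by maximal orders. The Faltings height of this product [Ts] and the degree of its field of definition are polynomially bounded in $\delta$. The isogeny theorem [MW1] then bounds the Faltings height of $A_m$ polynomially in $D$.

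Now take the product of the two conjugates. The discriminant of its endomorphism ring, for the Rosati form, is polynomially bounded in the height and the field degree ([MW2], [GR]). By Minkowski's second theorem, the homomorphisms between the two factors are spanned over $\mathbb Q$ by elements of polynomially bounded length. The degree is a non-zero polynomial of degree $2g$ on this space. So some combination with coefficients in $\{0,\dots,2g\}$ is an isogeny.

We also use one case of the mixed André–Oort Theorem.

**Theorem 2.8** ([Ga1], [Ts]). *If $\mathcal A$ has maximal variation, a section which is torsion at a Zariski dense set of CM points is a torsion section.*

### 2.6. Counting

The following is a direct consequence of the $p$-adic Pila–Wilkie Theorem for families, in its version with blocks [CCL, §4].

**Theorem 2.9.** *Fix a subanalytic family of subsets of $\mathbb Z_p^n$, and fix $\eta>0$. There is a constant $c$ with the following property. If $Z$ belongs to the family and $H\ge1$, then the points of $Z\cap\mathbb Z^n$ of height at most $H$ lie on at most $cH^\eta$ algebraic varieties over $\mathbb Q_p$, each of dimension at most $\dim Z$ and degree at most $c$.*

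## 3. Analytic derivations

Fix a non-principal ultrafilter on $\mathbb N$. The words *almost all $i$*, and all limits in $i$, refer to it. We write ${}^*\mathbb K$ for the ultrapower of $\mathbb K$. A sequence $(\sigma_i)$ in ${\rm Gal}(\overline{\mathbb Q}_p/\mathbb Q_p)$ acts on ${}^*\mathbb C_p$.

Let $L/\mathbb Q_p$ be finite, and let $\mathbb K$ be $L$ or $\mathbb C_p$. Let $\mathcal F$ be a countable set of analytic functions over $L$. Each $f\in\mathcal F$ is defined on an affinoid subdomain $\mathfrak B_f$ of a smooth affine variety which is defined over $\mathbb Q$. A derivation $\partial$ of ${}^*\mathbb K$ attaches a tangent vector $\partial v$ to every ${}^*\mathbb K$-point $v$ of such a variety.

**Definition 3.1.** For a subfield $P\subset{}^*\mathbb K$, let ${\rm Der}(\mathcal F,P)$ be the ${}^*\mathbb K$-vector space of the derivations of ${}^*\mathbb K$ which vanish on $P$ and satisfy
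$$\partial(f(v))=df_v(\partial v)\qquad\text{for all }f\in\mathcal F,\ v\in{}^*\mathfrak B_f(\mathbb K).$$
A subset of ${}^*\mathbb Z_p^d$ is *thin* if it is an ultraproduct of sets of dimension less than $d$ taken from one subanalytic family.

**Lemma 3.2.**

1. *Let $\mathbb K=\mathbb C_p$. Let $\mathcal G$ be a group of sequences in ${\rm Gal}(\overline{\mathbb Q}_p/L)$, with fixed field $P\subset{}^*\mathbb C_p$. If $b\in{}^*\mathcal O_{\mathbb C_p}$ has an infinite $\mathcal G$-orbit, then $\partial b\ne0$ for some $\partial\in{\rm Der}(\mathcal F,P)$.*
2. *Let $\mathbb K=L$, and let $k\subset{}^*L$ be a countable field. For $(u_1,\dots,u_d)\in{}^*\mathbb Z_p^d$ outside a countable union of thin sets, there are $\partial_1,\dots,\partial_d\in{\rm Der}(\mathcal F,k)$ with $\partial_ju_l=\delta_{jl}$.*

*Proof.* Let $P$ be any subfield, and suppose that all of ${\rm Der}(\mathcal F,P)$ kills $b\in{}^*\mathcal O_{\mathbb K}$. By duality, $db\in\Omega_{{}^*\mathbb K/P}$ is a linear combination of finitely many elements $d(f_j(v_j))-(df_j)_{v_j}$.

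Put $w=(b,(v_j))$. In characteristic $0$, the linear relations among the differentials of finitely many elements come from their polynomial relations over $P$. We apply this to the coordinates of $w$ and the values $f_j(v_j)$. We obtain functions $h_1,\dots,h_n$ on the product of the closed unit disc and the $\mathfrak B_{f_j}$, each a polynomial over $P$ in the coordinates and the $f_j$, such that at $w$
$$h_1=\dots=h_n=0,\qquad dh_1\wedge\dots\wedge dh_n\ne0,\qquad dY\wedge dh_1\wedge\dots\wedge dh_n=0. \tag{1}$$
Here $Y$ is the coordinate of the disc, and we have kept only a maximal set of $h_l$ with independent differentials.

Give the coefficients of these polynomials arbitrary values in $\mathbb C_p$. The equalities in (1) define a Zariski closed subset of an affinoid, which has finitely many irreducible components. On a component which meets the open condition, $dY$ vanishes generically, so $Y$ is constant. Thus $Y$ takes finitely many values on the solutions of (1).

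These finite sets form a rigid subanalytic family of subsets of the line, so their cardinalities are bounded [LR]. Hence $Y$ also takes finitely many values on the solutions of (1) in the ultrapower.

In part 1, the group $\mathcal G$ permutes the solutions of (1). So $b$ would have a finite orbit.

In part 2, take $b=u_j$ and $P=k(u_l:l\ne j)$. After clearing denominators, the $h_l$ are polynomials over $k$ in the variables above and the $u_l$ with $l\neq j$. There are countably many such systems. The tuples $(u_1,\dots,u_d)$ for which a given system has an $L$-rational solution with $Y=u_j$ form a subanalytic set. It has finite fibres over the other $d-1$ coordinates, so it is thin. Outside these sets, some element of ${\rm Der}(\mathcal F,P)$ does not kill $u_j$, and we rescale it. ∎

## 4. CM points over local fields

Let $L$ be a finite extension of $\mathbb Q_p$ containing all extensions of degree at most $2^g$. Let $\varpi$ be a uniformizer, $q$ the cardinality of the residue field, and $e_L$ the ramification index.

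Let $\lambda_n$ be a primitive $\varpi^n$-division point of a Lubin–Tate group, and put $L_n=L^{\rm ur}(\lambda_n)$ for $n\geq1$. Then $L^{\rm ab}=\bigcup L_n$, and $L_n$ is the fixed field of $U^n=1+\varpi^n\mathcal O_L$. By Theorem 2.7, every CM point of $\mathbb M$ is integral and defined over $L^{\rm ab}$.

**Lemma 4.1.** *Let $y\in V(\overline{\mathbb Z}_p)$ have degree at most $c$ over $L_n$. Let $q'\in\{1,q\}$ and $|p|\le\rho<1$. Suppose that $\sigma_0\in{\rm Gal}(L_n/L)$ satisfies $|\sigma_0a-a^{q'}|\le\rho$ for all $a\in\mathcal O_{L_n}$. Then $\sigma_0$ has an extension $\sigma\in{\rm Gal}(\overline{\mathbb Q}_p/L)$ with $|\sigma y-y^{q'}|\le\rho^{1/c}$.*

*Proof.* Take any extension $\sigma$, and let $y'$ run over the conjugates of $y$ over $L_n$. The polynomial $\prod_{y'}(Y_0+\sum_jy'_jY_j)$ has coefficients in $\mathcal O_{L_n}$. Modulo elements of absolute value at most $\rho$, we therefore have
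$$\prod_{y'}\Big(Y_0+\sum_j\sigma(y'_j)Y_j\Big)\equiv\prod_{y'}\Big(Y_0+\sum_j(y'_j)^{q'}Y_j\Big).$$
The substitution $Y_0=-\sum_jy_j^{q'}Y_j$ kills the right side. By Gauss's Lemma, $\prod_{y'}|\sigma y'-y^{q'}|\le\rho$. So the factor of some $y'$ is at most $\rho^{1/c}$. Compose $\sigma$ with an automorphism over $L_n$ which sends $y$ to this $y'$. ∎

**Lemma 4.2.** *Let $y_i\in V(\overline{\mathbb Z}_p)$ lie above CM points $m_i$. Suppose that $[L(y_i):L(m_i)]$ is bounded and that $[L(m_i):L]\to\infty$. Then there is a set of sequences $\sigma=(\sigma_i)$ in ${\rm Gal}(\overline{\mathbb Q}_p/L)$ with the following properties.*

1. *For each $\sigma$ there are $d\in\{0,1\}$ and $\rho<1$ such that, for almost all $i$, $\sigma_i$ induces $a\mapsto a^{q^d}$ on $\overline{\mathbb F}_p$ and $(y_i,\sigma_iy_i)\in\mathfrak T(q^d,\rho)$.*
2. *The point $m=(m_i)$ has an infinite orbit under the group which these sequences generate.*

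*Proof.* Let $n_i\geq1$ be minimal such that $m_i$ is defined over $L_{n_i}$.

Suppose first that $n_i=n$ for almost all $i$. The Frobenius $\sigma_0$ of the unramified extension $L_n/L(\lambda_n)$ satisfies $|\sigma_0a-a^q|\le|\lambda_n|$ on $\mathcal O_{L_n}$. The length of the $\sigma_0$-orbit of $m_i$ tends to infinity. The extensions given by Lemma 4.1 form one sequence, and it suffices.

Suppose now that $n_i\to\infty$. Fix $k\ge1$, and write $n=n_i$, which we may assume larger than $k+e_L$. An element $u\in U^{n-k}$ translates $\lambda_n$ by a $\varpi^k$-division point. Since $\mathcal O_{L_n}=\mathcal O_{L^{\rm ur}}[\lambda_n]$, we get $|ua-a|\le|\lambda_k|$ on $\mathcal O_{L_n}$. So Lemma 4.1 applies, with $q'=1$ and a radius independent of $i$.

Let $p^j$ be the size of the orbit of $m_i$ under $U^{n-k}$. Then $(U^{n-k})^{p^j}=U^{n-k+je_L}$ fixes $m_i$. The minimality of $n$ gives $j\ge k/e_L$. We thus obtain at least $p^{k/e_L}$ sequences with distinct values at $m$. Take them for all $k$. ∎

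**Lemma 4.3.** *Let $y\in V(\overline{\mathbb Z}_p)$ lie above a CM point $m$. There are a canonical frame, with ${\rm Fil}\,\mathcal H_y$ spanned by $e_1,\dots,e_g$, and integers $a_0=0,a_1,\dots,a_{2g}$ with the following property. If $\sigma\in{\rm Gal}(\overline{\mathbb Q}_p/L)$ induces $a\mapsto a^{q^d}$ on $\overline{\mathbb F}_p$, with $d\in\{0,1\}$, then $\epsilon:\mathcal M_y\to\mathcal M_{\sigma y}$ satisfies*
$$\epsilon(e_j)=\varpi^{da_j}\sigma(e_j).$$

*Proof.* Let $\breve L$ be the completion of $L^{\rm ur}$. Choose a CM algebra $E\subset{\rm End}(A_m)\otimes\mathbb Q$ of degree $2g$. Its $2g$ characters take values in $L$. They split the isocrystal of the reduction of $A_m$, with scalars extended to $\breve L$, into $2g$ lines. The Hodge subspace is spanned by $g$ of them.

Inertia acts trivially on the reduction and on $\breve L$. So for $d=0$ any generators of these lines will do.

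For $d=1$, the semilinear operator $\sigma^{-1}\epsilon$ on the isocrystal over $\breve L$ does not depend on the choice of $\sigma$. It commutes with $E$ and is $L$-linear, so it preserves each line. Every unit of $\breve L$ has the form $\sigma^{-1}(b)/b$. Hence each line has a generator which this operator multiplies by a power of $\varpi$. ∎

## 5. Reduction to a finite stabilizer

We prove Theorem 1.2 by induction on $\dim S$. If $S$ is a point, the multisections are points and there is nothing to prove.

A sequence is *generic* in a variety if every proper closed subset over $\overline{\mathbb Q}$ misses almost all of its terms. A *bad sequence* consists of CM points $s_i$, generic in $S$, of $\Gamma$-multisections $\Delta_i\not\subset X$, and of points $x_i\in\Delta_i\cap X$ above $s_i$. The variety $S$ has countably many closed subsets. So a bad sequence exists whenever the theorem fails.

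**Lemma 5.1.** *If a bad sequence exists, then one exists, over a base of the same dimension, with the following properties.*

1. *$S$ is smooth, and $\mathcal A$ is the pull-back of the universal family by a quasi-finite map $\mu:S\to\mathbb M$.*
2. *$X$ is irreducible, $(x_i)$ is generic in $X$, and ${\rm Ue}(X)\ne X$.*

*Proof.* Three operations preserve the existence of a bad sequence.

First, we may shrink $S$ or pass to an irreducible finite étale cover. In the second case we lift $x_i$, and take a component of the preimage of $\Delta_i$ through the lift. This component maps onto $\Delta_i$.

Second, we may replace $X$ by the smallest closed subset containing almost all $x_i$. It is irreducible, it dominates $S$, and $(x_i)$ is generic in it.

Third, assume that this has been done. Let $\beta:\mathcal A\to\mathcal A'$ be a homomorphism, with $\mathcal A'$ isogenous to $\mathcal A$, such that $X$ is stable under the identity component of $\ker\beta$. Then we may replace $X,\Gamma,\Delta_i,x_i$ by their images. Indeed, $X$ is an irreducible component of $\beta^{-1}\beta(X)$, and almost all $x_i$ lie on no other component. So $\beta(\Delta_i)\subset\beta(X)$ would imply $\Delta_i\subset X$.

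The first two operations make $X_{\bar\eta}$ irreducible. After a further cover, Poincaré's reducibility theorem gives a homomorphism $\beta$ whose kernel has the same identity component as the stabilizer of $X_{\bar\eta}$. We can take $\mathcal A'$ principally polarized, with a level $3$ structure. The generic fibre of $\beta(X)$ has finite stabilizer. Finally we shrink $S$. ∎

## 6. Recap

From now on we assume that Theorem 1.2 holds over bases of smaller dimension, and that we have a bad sequence as in Lemma 5.1. We keep the following notation.

- $\gamma_1,\dots,\gamma_r$ generate $\Gamma$.
- $K$ is a number field over which $S,\mu,X$ and the $\gamma_j$ are defined. The field $L$ of §4 contains $K$.
- For $x\in\mathcal A_s$, we put $y(x)=(x,\gamma_1(s),\dots,\gamma_r(s))\in\mathbb Y$. This map is quasi-finite.
- $m_i=\mu(s_i)$, $y_i=y(x_i)$ and $D_i=[\mathbb Q(m_i):\mathbb Q]$. By Theorem 2.7, $D_i\to\infty$.
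- $\Delta_i$ is a component of $[N_i]^{-1}\delta_i(S)$, where $\delta_i=\sum_jn_{ij}\gamma_j$. This variety is étale over $S$, so its components are disjoint.
- $\phi^{(i)}=(N_i,-n_{i1},\dots,-n_{ir})$, so that $\phi^{(i)}(y_i)=0$.
- $x,s,m,y,\phi$ denote the corresponding objects over ${}^*\mathbb C_p$. The points $x$ and $s$ are generic in $X$ and $S$ over $\overline{\mathbb Q}$.

Almost all $x_i$ lie in $(X_{s_i}\setminus{\rm Ue}(X))\cap\Gamma_{s_i}^{\rm div}$. This set is stable under conjugation over $K(s_i)$, and it has bounded cardinality by Theorem 2.1. As $\mu$ is quasi-finite,
$$[K(x_i):K(m_i)]\ \text{ is bounded.}\tag{2}$$
We may replace each pair $(x_i,\Delta_i)$ by a conjugate over $K$. This preserves all of the above and does not change $\phi^{(i)}$.

## 7. The proof of Theorem 1.2

We first deduce the theorem from Propositions A and B, which are proved in §8 and §9.

*Proof of Theorem 1.2.* The two propositions give an irreducible closed subvariety $X'\subset X$ over ${}^*\mathbb C_p$, containing $x$. It is an ultraproduct of varieties $X'_i\subset\Delta_i$. The map $\mu\pi$ is generically finite on $X'$, and the closure of its image is $\nu({\rm Sh}_1\times\{b\})$, with $\dim{\rm Sh}_1>0$ and $b=(b_i)$.

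The variety $\nu({\rm Sh}_1\times\{b_i\})$ contains the CM point $m_i$, so $b_i$ is special. Let $Z\subset{\rm Sh}_2$ be the locus of $b$ over $\overline{\mathbb Q}$. Then $\nu({\rm Sh}_1\times Z)$ lies in the closure of $\mu(S)$. Hence $\dim Z<\dim S$.

The set $X'\setminus{\rm Ue}(X)$ is open in $X'$ and contains $x$. So, for a Zariski dense set of special points $a\in{\rm Sh}_1(\overline{\mathbb Q})$, we can choose a point
$$x_a=(x_{a,i})\in X'\setminus{\rm Ue}(X)\qquad\text{above }\nu(a,b).$$
These points are Zariski dense in $X'$. Let $S_a\subset S$ be the locus of $\pi(x_a)$ over $\overline{\mathbb Q}$. It has dimension $\dim Z$. A closed subset containing all the $S_a$ contains $\pi(X')$, hence $s$. So the union of the $S_a$ is dense in $S$.

Fix $a$. The points $\pi(x_{a,i})$ are CM, and they form a generic sequence in $S_a$. Let $\Delta_{a,i}$ be a component of $\Delta_i\cap\pi^{-1}(S_a)$ through $x_{a,i}$. By the induction hypothesis, $\Delta_{a,i}\subset X$ for almost all $i$. It is not contained in ${\rm Ue}(X)$. Theorem 2.1, applied at the geometric generic point of $S_a$, shows that there are only finitely many such multisections. Therefore
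$$\Delta_{a,i}=\Delta_a\quad\text{is independent of }i,\text{ for almost all }i.\tag{3}$$

Let $\Gamma_a\subset\Gamma$ be the group of the sections which are torsion on $S_a$. The CM points of the $S_a$ are dense in $S$. By Theorem 2.8, $\bigcap_a\Gamma_a$ is the torsion subgroup of $\Gamma$. The $\Gamma_a$ are saturated, so a finite non-empty set of points $a$ already gives this intersection.

Let $i,j$ satisfy (3) for all $a$ in this finite set. Then $N_j\delta_i-N_i\delta_j$ vanishes on each of these $S_a$. So it is a torsion section with a zero, and it vanishes. Thus $\Delta_i$ and $\Delta_j$ are components of the same étale cover $[N_iN_j]^{-1}(N_j\delta_i)(S)$. Both contain $\Delta_a$, so they coincide.

Hence almost all $\Delta_i$ equal one multisection $\Delta$. As $(x_i)$ is generic, $X\subset\Delta$. As $X$ dominates $S$, $X=\Delta$. This contradicts $\Delta_i\not\subset X$. ∎

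*Proof of Theorem 1.3.* By Theorem 1.2, the $\Gamma$-multisections contained in $X$ are dense in $X$. So $X_{\bar\eta}\cap\Gamma_{\bar\eta}^{\rm div}$ is dense in $X_{\bar\eta}$. Apply Theorem 2.1 to each component. ∎

*Proof of Corollary 1.4.* For part 1, take for $X$ the zero section.

For part 2, apply Theorem 1.2 over each component $T$ of the closure of the CM points of $S$. Repeat with $T\setminus T^\circ$ in place of $S$. The process stops and gives a finite list of varieties $T$, each with dense CM points. Every CM point $s$ lies in some $T^\circ$. If $\gamma(s)\in X$, then $T\subset\gamma^{-1}(X)$. ∎

## 8. Part I: Galois conjugates and the construction of a derivation

If $y$ is defined over a field with a derivation $\partial$, the connection induces an operator $\nabla_\partial$ on $\mathcal M_y$. In an algebraic trivialization over $\mathbb Q$, it is $\partial$ plus the connection matrix evaluated on $\partial y$.

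**Proposition A.** *After replacing the $x_i$ by conjugates over $K$, there are a field $\mathbf F\subset{}^*\mathbb C_p$ containing $K(x,\phi)$, a derivation $\partial$ of $\mathbf F$, and a frame at $y$ over $\mathbf F$, with period $(\tau,z)$, such that:*

1. *$\partial m\ne0$, $\partial\phi=0$ and $\phi(z)=0$;*
2. *the matrix of $\nabla_\partial$ in this frame has entries in the field of constants $\mathbf F^\partial$;*
3. *either $\tau$ is constant, or it is algebraic over $\mathbf F^\partial(t)$ for some $t\in\mathbf F$ with $\partial t=1$.*

*Proof.* Consider the maximum of $[L(m'):L]$ over the conjugates $m'$ of $m_i$ over $K$.

**Case 1. The maximum tends to infinity.**

After conjugation, $[L(m_i):L]\to\infty$. Almost all $y_i$ are integral points of one chart $V$. By (2), Lemma 4.2 applies. Let $\mathcal G$ be the group generated by the sequences it provides, and let $P$ be its fixed field in $\mathbf F={}^*\mathbb C_p$. Note that $P$ contains ${}^*L$, hence the coordinates of $\phi$.

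Let $\mathcal F$ consist of the matrix entries of $\epsilon$ on all the affinoids $\mathfrak T(1,\rho)$ and $\mathfrak T(q,\rho)$. Put $\mathcal D={\rm Der}(\mathcal F,P)$. The group $\mathcal G$ acts on $\mathcal D$ by conjugation. By Lemma 3.2, applied to an affine coordinate of $m$, some $\partial_0\in\mathcal D$ has $\partial_0m\ne0$.

Lemma 4.3 gives a canonical frame $e$ at $y$, in which $\tau$ is a coordinate subspace. By Lemma 2.6, $\phi(z)=0$. Let $\Theta(\partial)$ be the matrix of $\nabla_\partial$ in this frame. It is linear in $\partial$, so
$$\mathfrak h=\{\Theta(\partial):\partial\in\mathcal D\}$$
is a vector space over $\mathbf F$. We claim that $\mathfrak h$ has a basis with entries in $P$.

Let $\sigma$ be one of the generators of $\mathcal G$. At the point $(y,\sigma y)$ we have $\epsilon(e)=\sigma(e)\Lambda$, where $\Lambda$ is diagonal with entries of the form $\varpi^a$, $a\in{}^*\mathbb Z$. These entries lie in $P$.

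Take $\partial\in\mathcal D$, and put $\partial'=\sigma\partial\sigma^{-1}$. The connection is defined over $\mathbb Q$, so the matrix of $\nabla_{\partial'}$ in the frame $\sigma(e)$ is $\sigma(\Theta(\partial))$. On the other hand, $\epsilon$ is horizontal and $\partial'$ satisfies the chain rule for its entries. So $\epsilon$ commutes with $\nabla_{\partial'}$, and the matrix of $\nabla_{\partial'}$ in the frame $\epsilon(e)$ is $\Theta(\partial')$. Comparing the two frames gives
$$\sigma(\Theta(\partial))=\Lambda\,\Theta(\partial')\,\Lambda^{-1},\qquad\text{hence}\qquad\sigma(\mathfrak h)=\Lambda\mathfrak h\Lambda^{-1}.\tag{4}$$

View matrices as vectors, and take the reduced echelon basis of $\mathfrak h$. Conjugation by $\Lambda$ multiplies each coordinate by a power of $\varpi$. The reduced echelon basis is unique. So by (4) each of its entries $\theta$ satisfies $\sigma\theta=\varpi^a\theta$ for some $a\in{}^*\mathbb Z$. The $\sigma_i$ are isometries, so $\theta=0$ or $a=0$. In both cases $\sigma\theta=\theta$, which proves the claim.

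By Kodaira–Spencer, $\partial m=0$ if and only if $\Theta(\partial)$ preserves $\tau$. This is a linear condition, and it fails for $\Theta(\partial_0)$. So it fails for some element $\Theta(\partial)$ of our basis. This $\partial$ has the required properties.

**Case 2. The maximum is bounded.**

A local field has finitely many extensions of bounded degree. By (2), for almost all $i$, all conjugates of $x_i$ over $K$ are defined over one finite extension $F$ of $L$.

Around each $y_*\in\mathbb Y(\mathcal O_F)$, Theorem 2.5 with $q=1$ transports a canonical frame to a horizontal canonical frame on a closed ball, analytic over $F$. We take the ball so small that $\tau$ separates the points of its image in $\mathbb M$. Finitely many such balls cover $\mathbb Y(\mathcal O_F)$.

Consider the conjugates of $x_i$ over the compositum of $K$ and the reflex field of $m_i$. By the box principle, there are one ball $\mathfrak B$ and a constant $c_1>0$ with the following property. For almost all $i$, there is a set $\mathcal P_i$ of at least $c_1D_i$ such conjugates $x'$, with $y(x')\in\mathfrak B$ and with pairwise distinct periods $\tau(x')$.

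All points of $\mathfrak B$ have the same polarized reduction $\bar A$. Identify the lattice ${\rm End}(\bar A)$ with $\mathbb Z^n$. In the horizontal frame it acts by constant matrices. After enlarging $F$, their entries lie in $F$.

Fix an element of $\mathcal P_i$, with period $\tau_i^0$. Theorem 2.7 gives isogenies from its abelian variety to those of the other elements. Reduction preserves the Rosati form, which is positive definite on ${\rm End}(\bar A)$. So, for each $x'\in\mathcal P_i$, we obtain $u(x')\in\mathbb Z^n$ with
$$\tau(x')=u(x')\,\tau^0_i,\qquad u(x')\text{ of height at most }H_i=c_2D_i^{\kappa}.\tag{5}$$
The $u(x')$ are pairwise distinct, and $H_i\to\infty$.

Let $\mathcal P$ be the ultraproduct of the $\mathcal P_i$. We call an ultraproduct of subsets $\mathcal Q_i\subset\mathcal P_i$ *large* if, for some real $\eta>0$, we have $\#\mathcal Q_i\ge H_i^\eta$ for almost all $i$. The set $\mathcal P$ is large. If a finite union is large, then one of its terms is large.

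Choose an algebraic variety $Z\subset\mathbb A^n$ over ${}^*\mathbb Q_p$, of minimal dimension $d$, such that
$$\mathcal Q=\{x'\in\mathcal P:u(x')\in Z\}$$
is large. Then $d\ge1$. Choose integral linear forms $u_1,\dots,u_d$ which define a finite map $Z\to\mathbb A^d$.

The preimage in $Z$ of a thin set is an ultraproduct of sets of dimension less than $d$ from one subanalytic family. It cannot contain $u(x')$ for a large set of $x'$. Otherwise Theorem 2.9, with half the exponent of that set, would give a variety of dimension less than $d$ with the same property.

Let $\mathcal F$ consist of the entries of the horizontal frame on $\mathfrak B$. Let $k\subset\mathbf F={}^*F$ be a countable field containing $K$, over which $\phi$, $\tau^0$, $Z$ and the action of ${\rm End}(\bar A)$ are defined. We remove from $\mathcal Q$ the following elements:

- those for which $(u_1,\dots,u_d)$ lies in one of the thin sets of Lemma 3.2, part 2;
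- those for which $\tau(x')$ is algebraic over $k$.

We have removed countably many ultraproducts, none of which is large. By the countable saturation of the ultrapower, some element remains. We take it as our point $x$, with the horizontal frame.

Lemma 3.2 gives $\partial_1,\dots,\partial_d\in{\rm Der}(\mathcal F,k)$ with $\partial_ju_l=\delta_{jl}$. By (5), $\tau$ is algebraic over $k(u_1,\dots,u_d)$. It is not algebraic over $k$, so $\partial_j\tau\ne0$ for some $j$. Put $\partial=\partial_j$ and $t=u_j$. Then part 3 holds.

By the chain rule, the matrix of $\nabla_\partial$ in the horizontal frame is zero, which gives part 2. Since $\partial\tau\ne0$, we have $\partial m\ne0$. Finally $\partial\phi=0$ by the choice of $k$, and $\phi(z)=0$ by Lemma 2.6. ∎

## 9. Part II: Ax–Schanuel and the persistence of the relations

**Proposition B.** *Assume the conclusion of Proposition A. There is an irreducible closed subvariety $X'\subset X$ over ${}^*\mathbb C_p$, containing $x$, with the following properties.*

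1. *The map $\mu\pi$ is generically finite on $X'$. The closure of its image is $\nu({\rm Sh}_1\times\{b\})$, where $\nu$ is as in Theorem 2.3, $\dim{\rm Sh}_1>0$ and $b\in{\rm Sh}_2({}^*\mathbb C_p)$.*
2. *$X'$ is the ultraproduct of irreducible varieties $X'_i$ over $\mathbb C_p$ with $X'_i\subset\Delta_i$ for almost all $i$.*

*Proof.* **The complex germ.** Let $\mathbf F_0\subset\mathbf F$ be the differential field generated over $K$ by $x$, $\phi$, the frame, and the finitely many elements which occur in part 3 of Proposition A. Let $C_0$ be its field of constants.

By Seidenberg's Theorem [Se], $\mathbf F_0$ embeds as a differential field in the meromorphic functions on a disc. We call the coordinate of the disc $t$. After a translation, this agrees with the element $t$ of Proposition A, when that element is present.

Extend $C_0\to\mathbb C$ to the algebraic closure $\overline C_0$ of $C_0$ in ${}^*\mathbb C_p$. This fixes an embedding of $\overline{\mathbb Q}$ in $\mathbb C$, which we use for all statements over $\mathbb C$.

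Let $X'$ be the locus of $x$ over $C_0$. The fields $\mathbf F_0$ and $\mathbb C$ are linearly disjoint over $C_0$. So $X'$ is geometrically irreducible, and $X'_{\mathbb C}$ is the Zariski closure of the germ $x(t)$. On a smaller disc this germ is holomorphic and avoids ${\rm Ue}(X)$.

Let $W$ be the smallest weakly special subvariety containing $y(t)$. Since $\partial m\ne0$, we have $\dim S_W>0$. By Theorem 2.3, over a finite cover of $X'_{\mathbb C}$ there are an abelian subscheme $\mathcal B\subset\mathcal A^{r+1}$ and an isotrivial section $w$ such that
$$y-w\in\mathcal B,\qquad \dim W=\dim S_W+\dim B.$$
Here we have lifted the germ to the cover, and $B$ is the fibre of $\mathcal B$ at a general value of $t$. The form $\phi$ is now a constant vector in $\mathbb C^{r+1}$, with $\phi_0\ne0$. Put
$$l=\dim\phi({\rm Lie}\,B).$$

**A dimension estimate.** Let $\xi$ be the constant matrix of $\nabla_\partial$. The frame of Proposition A is obtained from a horizontal frame by a matrix $\Phi_0\exp(t\xi)$, with $\Phi_0$ constant. Let $\alpha_1,\dots,\alpha_k$ be a basis of the group generated by the eigenvalues of $\xi$. The entries of this matrix lie in the algebraic closure $\mathcal E$ of $\mathbb C(t,e^{\alpha_1t},\dots,e^{\alpha_kt})$.

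The change of frame consists of a matrix $\Phi$ acting on $\mathcal H$ and a translation $v$ of $e_0$. So the period in the horizontal frame is
$$\tilde\tau=\Phi\tau,\qquad\tilde z=\Phi z-v.$$
By Proposition A, $\tau$ is defined over $\mathcal E$ and $\phi(z)=0$. Hence $\tilde\tau$ and $\phi(\tilde z)=-\phi(v)$ are defined over $\mathcal E$.

Since $y-w\in\mathcal B$ and $w$ is isotrivial, $\tilde z$ lies in the image modulo $\tilde\tau$ of a constant translate of $H_1(B,\mathbb C)$. This image is a translate of ${\rm Lie}\,B$. Fixing $\phi(\tilde z)$ cuts it down to an affine space over $\mathcal E$ of dimension $\dim B-l$. The transcendence degree in Theorem 2.4 is therefore at most
$$(k+1)+\dim X'+(\dim B-l).$$
That theorem gives
$$\dim X'\ge\dim S_W+l.\tag{6}$$

**Proof of part 1.** Take $t$ general, so that in particular our cover is étale at the chosen point. Let $X''$ be an irreducible component through $x(t)$ of the fibre of $X'_{\mathbb C}\to S$. Let $B'$ be the abelian subvariety generated by $X''-x(t)$.

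Along $X''$ the abelian scheme and the $\gamma_j$ are constant, and hence so are $\mathcal B$ and $w$. It follows that $B'\times\{0\}^r\subset B$. As $\phi_0\ne0$, we get $l\ge\dim B'$. Together with (6), this gives
$$l\ge\dim B'\ge\dim X''\ge\dim X'-\dim\pi(X')\ge\dim X'-\dim S_W\ge l.$$
So all these numbers are equal, and $X''=x(t)+B'$. But $x(t)\notin{\rm Ue}(X)$. Hence $l=0$ and $\dim X'=\dim\pi(X')=\dim S_W$.

Theorem 2.3 now gives part 1 over $\mathbb C$. The varieties involved are defined over the algebraically closed field $\overline C_0$, so $b$ can be chosen over $\overline C_0\subset{}^*\mathbb C_p$.

**Proof of part 2.** Keep a general $t$, and let $A$ be the fibre of $\mathcal A$ there. Put
$$J=\{\psi\in\mathbb C^{r+1}:\psi({\rm Lie}\,B)=0\}.$$
The map $\mathbb C^{r+1}\to{\rm Hom}(B,A)\otimes\mathbb C\subset{\rm End}(B\times A)\otimes\mathbb C$ is defined over $\mathbb Q$. The elements of the last algebra which act trivially on ${\rm Lie}(B\times A)$ form a two-sided ideal. The algebra is semisimple, so this ideal is defined over $\overline{\mathbb Q}$. Hence $J$ is defined over $\overline{\mathbb Q}$.

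Since $l=0$, the vector $\phi$ satisfies the linear equations of $J$. These equations have algebraic coefficients, so $\phi^{(i)}\in J\cap\mathbb Z^{r+1}$ for almost all $i$.

Let $\psi_1,\dots,\psi_h$ be a basis of $J\cap\mathbb Z^{r+1}$. Each $\psi_j$ kills $B$, hence $\mathcal B$ by rigidity. So $\psi_j(y)=\psi_j(w)$ is an isotrivial section over $X'_{\mathbb C}$.

This property of the finitely many $\psi_j(y)$ is expressed by the existence of finitely many algebraic varieties and morphisms. It therefore holds over $\overline C_0$, and over ${}^*\mathbb C_p$. By Łoś's Theorem it holds over $X'_i$ for almost all $i$. For the same reason, almost all $X'_i$ are irreducible and contain $x_i$.

Now $\phi^{(i)}$ is an integral combination of the $\psi_j$. So $\phi^{(i)}(y)$ is an isotrivial section over $X'_i$. It vanishes at $x_i$, hence everywhere. Thus $X'_i$ lies in the component of $[N_i]^{-1}\delta_i(S)$ through $x_i$, which is $\Delta_i$. ∎

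## 10. Final remarks

### 10.1. The hypotheses

Theorem 1.2 fails if the parameter is not required to be CM. A non-torsion section of a non-isotrivial elliptic surface takes torsion values at infinitely many parameters, and we may take for $X$ the zero section.

It also fails without maximal variation. Take a CM elliptic curve $E$, the constant family over $S=E$, the group generated by the diagonal section, and again the zero section for $X$.

### 10.2. Limits of the method

The proof uses an ultrafilter and does not make $S^\circ$ effective. It also depends on Lemmas 4.2 and 4.3, which use class field theory and the CM decomposition of the isocrystal. We have no substitute for them at arbitrary parameters.
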